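# Resolution and Decision-DNNF have fixed-parameter size in incidence treewidth, with doubly exponential dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every CNF of length $N$ and incidence treewidth $k$ has a Decision-DNNF of size $2^{2^{O(k)}}N^{1+\varepsilon}$, for every fixed $\varepsilon>0$. If the CNF is unsatisfiable, it has a regular resolution refutation of the same size. This answers open questions in knowledge compilation and proof complexity. We also prove that the double exponential is necessary, even for general resolution. For $k\le(\log N)^{1/3}$, the worst-case size in all three models is $N^{\Theta(1+k/\log\log N)}$.

## 1. Introduction

The *length* $N$ of a CNF is its number of literal occurrences. Its *incidence graph* joins each clause to its variables, and $k\ge1$ denotes an upper bound on the treewidth of this graph. A size bound is *fixed-parameter* (FPT) if it has the form $f(k)N^{O(1)}$. Logarithms are binary.

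A *Decision-DNNF* is a DAG with constant sinks, decision nodes and binary conjunction nodes. A tested variable does not occur below its test, and the two sides of a conjunction share no variable. These circuits are the traces of DPLL with component caching [12]. A resolution refutation is *regular* if no path resolves twice on the same variable. Size means the number of nodes or clauses.

### Previous results

Razgon [16] showed that CNFs of incidence treewidth $k$ have OBDDs of size $N^{O(k)}$. He also showed that an exponent linear in $k$ is necessary, even for the more restrictive primal treewidth. For primal treewidth, decomposable conjunctions remove this obstacle: Decision-DNNFs have FPT size [14], as do resolution refutations [17]. For incidence treewidth, the more general deterministic DNNFs have FPT size [3]. Two questions remained open.

1. Do all CNFs have Decision-DNNFs of FPT size in incidence treewidth? See Calì, Capelli and Razgon [5] and Calì and Razgon [7, Open Question 1].
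2. Do all unsatisfiable CNFs have resolution refutations of FPT size in incidence treewidth? See [5] and Szeider's problem in [10, §4.14]. The working hypothesis of [6] was that regular resolution does not.

Imanishi [13] proved an FPT bound for regular resolution in incidence *pathwidth*. Calì and Razgon [6] treated "one-sided" decompositions. Lower bounds for fragments of Decision-DNNF appear in [5, 7].

Most recently, Cai and Li [4] (October 2026) obtained FPT bounds for weighted variants of incidence treewidth. They also constructed regular refutations of size $Nq^{O(k)}$ for clause width $q$. They list Question 2 as open. For unrestricted clause width, the best general bound for both questions was $N^{O(k)}$.

### New results

**Theorem 1.** Let $F$ be a CNF of length $N$ and incidence treewidth at most $k$. Then $F$ has a Decision-DNNF and, if unsatisfiable, a regular resolution refutation, of size at most

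- (a) $2^{(2/\varepsilon)^{O(k)}}N^{1+\varepsilon}$, for every $0<\varepsilon\le1$;
- (b) $N^{1+O(k/\log\log N)}$, if $N$ is large and $k\le(\log N)^{1/3}$.

**Theorem 2.** There are constants $c_0,C_0>0$ with the following property. For large $N$ and $C_0\log\log N\le k\le\sqrt{\log N}$, the CNFs of length at most $N$ and incidence treewidth at most $k$ include

- (a) an unsatisfiable CNF whose resolution refutations all have size at least $N^{c_0k/\log\log N}$;
- (b) a monotone CNF whose Decision-DNNFs all have size at least $N^{c_0k/\log\log N}$.

**Corollary 3.** The following hold for resolution, regular resolution and Decision-DNNF.

- For $1\le k\le(\log N)^{1/3}$, the worst-case size is $N^{\Theta(1+k/\log\log N)}$.
- For every fixed $a>1$, the least $f$ for which $f(k)N^a$ is a general upper bound satisfies $f(k)=2^{2^{\Theta(k)}}$.

*Proof.* For the first claim, only the lower bound for $k<C_0\log\log N$ remains. An unsatisfiable implication chain and a single long clause give $\Omega(N)$.

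For the second claim, let $A=\max(C_0,(a+1)/c_0)$ and $N=\lfloor2^{2^{k/A}}\rfloor$. For large $k$, Theorem 2 gives $f(k)N^a\ge N^{a+1}$, so $f(k)\ge N$. Theorem 1(a) gives the upper bound. ∎

The only nontrivial external result we use is due to Bodlaender [2]: *an $n$-vertex graph of treewidth $k$ has a rooted binary tree decomposition of width at most $3k+2$ and depth $O(\log n)$*, with an absolute implied constant.

Sections 2, 3 and 4 have independent notation.

## 2. The upper bound

To split off a subtree, we must dispose of the $O(k)$ clauses crossing its boundary. Searching each one for a true literal leaves $O(k)$ positions to remember, which gives $N^{O(k)}$ states.

Instead, on finding a true literal we split off an entire smaller subtree around it. Its position then matters only up to that subtree. We treat successive clauses at geometrically increasing depths. The cost of remembering the earlier positions is paid for by the drop in height of the next recursive calls.

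### 2.1 Traces

We may assume that $N\ge2$ and that no clause is empty or tautological. Let $E$ be the set of occurrences $(\ell,C)$ with $\ell\in C$, and let $E(C)$ be the set of occurrences in $C$. For a literal $\ell$, put
$$\Delta(\ell)=\{\text{occurrences of the variable of }\ell\}\ \cup\ \bigcup_{C\ni\ell}E(C).$$

For $L\subseteq E$, a clause $C$ is *live* if $E(C)\cap L\neq\emptyset$. The CNF $F[L]$ consists of the live clauses, each restricted to its occurrences in $L$. Call $L$ *proper* if
$$C\text{ live and }(\ell,C)\in E\setminus L\quad\Longrightarrow\quad\Delta(\neg\ell)\cap L=\emptyset .$$
The set $E$ is proper. We use two moves on proper sets.

- **Decide** a variable $x$ occurring in $L$. For each $\ell\in\{x,\neg x\}$, the result is $\bot$ if $\ell$ falsifies a clause of $F[L]$, and is $L\setminus\Delta(\ell)$ otherwise.
- **Split** $L$ into two nonempty parts sharing no variable and no clause.

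Both moves preserve properness. In a decision, properness ensures that every live clause containing $\ell$ still contains it in $F[L]$. So the result represents $F[L]$ restricted by $\ell$.

A *trace* is a family of nonempty proper sets containing $E$, with one move chosen for each set. Every result of a chosen move must be in the family or equal to $\emptyset$ or $\bot$. Moves shrink sets, so a trace is acyclic.

**Lemma 4.** A trace of size $s$ gives a Decision-DNNF for $F$ of size $O(s)$. If $F$ is unsatisfiable, it also gives a regular refutation of size $O(s)$.

*Proof.* The first claim is immediate. For the second, let $A(L)$ be the set of literals $\ell$ with $(\ell,C)\in E\setminus L$ for some live $C$. For each $L$ reachable from $E$ with $F[L]$ unsatisfiable, we derive a subclause of $A(L)$.

At a split, reuse the clause of an unsatisfiable part. At a decision on $x$, each outcome $\ell$ supplies a subclause of $A(L)\cup\{\neg\ell\}$. This is an original clause if the result is $\bot$, and comes from induction otherwise. Resolve the two clauses on $x$, or reuse one that omits $x$.

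Since $A(E)=\emptyset$, we obtain a refutation. It is regular because no path of the trace decides a variable twice. ∎

### 2.2 The procedures

Put $w=3k+3$. Take Bodlaender's decomposition of the incidence graph, and assign each occurrence to a bag containing its variable and its clause. From each bag, hang a balanced binary tree whose leaves are the occurrences assigned to it. Binarize, delete subtrees without occurrences, and suppress unary nodes.

This gives a binary tree of height $H=O(\log N)$ with leaf set $E$. Let $E_t$ be the set of leaves below $t$. Let $\partial t$ be the set of variables and clauses with occurrences both inside and outside $E_t$. Each $\partial t$ lies in one bag, so $|\partial t|\le w$.

For internal $t$, let $\mathrm{Fr}(t,d)$ list, from left to right, the descendants at distance $d$ and the leaves below $t$ at smaller distance. There are at most $2^d$ of them, and their leaf sets partition $E_t$.

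Fix a real $\lambda>0$ and define, for $0\le i\le w$,
$$b_0=2w,\qquad D_i=\lceil b_i/\lambda\rceil,\qquad b_{i+1}=b_i+D_i+2w .$$
Put $D=D_w$ and $B=2^{b_{w+1}}$. The $D_i$ are nondecreasing, and
$$D\le b_{w+1}\le3w(w+2)(1+1/\lambda)^{w+1}.\tag{1}$$

The following procedures act on a current set $L$. Both outcomes of every decision are explored, and a branch stops at $\bot$. In Search and Scan, the clause $C$ always has an occurrence in $E\setminus E_t$.

**Scan$(t,C,d)$.** Call Search$(u,C)$ for $u\in\mathrm{Fr}(t,d)$ in order. Return *hit* at the first hit. If there is none, return *miss*.

**Search$(t,C)$.**

1. If $C$ has no occurrence in $L\cap E_t$, return miss.
2. If $t$ is a leaf $(\ell,C)$, decide its variable. Return hit if $\ell$ is true, and miss otherwise.
3. Otherwise run Scan$(t,C,D_0)$. If it misses, return miss. If it hits, run Detach$(t)$ and return hit.

**Detach$(t)$.** If $t$ is a leaf, decide its variable if that occurrence is in $L$. Otherwise:

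1. Let $C_1,\dots,C_p$ be the clauses of $\partial t$, in a fixed order. Run Scan$(t,C_i,D_i)$ for $i=1,\dots,p$.
2. Decide, in turn, each variable of $\partial t$ that still occurs in $L\cap E_t$.
3. Split off $M=L\cap E_t$ and hand it to a separate process Compile$(t,M)$. Continue with $L\setminus E_t$. If either part is empty, no split move is recorded.

**Compile$(t,M)$.** Starting with $L=M$, call Detach$(u)$ for $u\in\mathrm{Fr}(t,D)$ in order.

Induction on height gives three facts:

- After Search or Scan, $C$ has no occurrence in $L\cap E_t$.
- After a hit, $C$ is not live.
- After Detach$(t)$, or a hit of Search$(t,C)$, we have $L\cap E_t=\emptyset$.

In particular, the split in Detach is legal, because no member of $\partial t$ occurs in $M$. Compile ends with the empty set and starts new processes only at proper descendants.

Hence the nonempty sets reached from Compile$(\mathrm{root},E)$ form a trace. If a set receives several moves, keep any one. It remains to count these sets.

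### 2.3 The effect of a call

Put $Z(t,C)=\bigcup_{(\ell,C)\in E_t}\Delta(\neg\ell)$. An operation is *inside $t$* if it decides a variable having an occurrence in $E_t$, or hands over a subset of $E_t$. All operations of a call at $t$ are inside $t$.

**Lemma 5.**

1. A miss of Search$(t,C)$ replaces $L$ by $L\setminus Z(t,C)$ if $C$ is live. Otherwise it leaves $L$ unchanged.
2. A sequence of operations inside $t$ that empties $L\cap E_t$ replaces $L$ by $L\setminus(E_t\cup U)$. Here $U$ belongs to a family of at most $3^w$ sets depending only on $t$.
3. Scan$(t,C,d)$ replaces $L$ by $L\setminus S$. Here $S$ belongs to a family of at most $2^{d+2w}$ sets depending only on $(t,C,d)$.

*Proof.* (1) A miss only falsifies the occurrences of $C$ in $L\cap E_t$. If $C$ is live, properness shows that $\Delta(\neg\ell)$ already misses $L$ for its other occurrences in $E_t$.

(2) Suppose $\ell$ is made true and its variable is not in $\partial t$. Then $\Delta(\ell)$ agrees outside $E_t$ with a union of sets $E(C)$, $C\in\partial t$. So $U$ is specified by one of three statuses for each boundary variable and one bit for each boundary clause.

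(3) By parts 1 and 2, there are at most $2+2^d3^w\le2^{d+2w}$ possibilities. ∎

Let $\mu(t)$ be the largest number of distinct sets at which one call of Search or Detach at $t$ makes a move. We count over all branches, maximize over proper inputs, and exclude the separate Compile processes.

**Lemma 6.** $\mu(t)\le B\,|E_t|\,2^{\lambda\,\mathrm{ht}(t)}$.

*Proof.* For a leaf, $\mu(t)\le1$. Let $t$ be internal. By Lemma 5(3), the scan numbered $i$, which uses depth $D_i$, starts from at most
$$P_i=\prod_{j<i}2^{D_j+2w}=4^{-w}2^{b_i}$$
different sets. Its starting set determines the input to each of its subcalls, because all earlier subcalls missed. Thus
$$\mu(t)\le\sum_{i=0}^wP_i\sum_{u\in\mathrm{Fr}(t,D_i)}\mu(u)+2^{w+1}P_{w+1}.$$

An internal $u\in\mathrm{Fr}(t,D_i)$ has height at most $\mathrm{ht}(t)-D_i$, and $P_i2^{-\lambda D_i}\le4^{-w}$. For leaves and for the last term, use $P_i\le4^{-w}B$. By induction, $\mu(t)$ is at most the claimed bound times $2(w+1)4^{-w}+2^{1-w}$, which is less than 1. ∎

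When Compile$(t,M)$ reaches $u$, the part already processed is a union of at most $D$ subtrees. These are rooted at the left siblings along the path from $t$ to $u$, as in the pathwidth arguments of [9, 16]. By Lemma 5(2), Detach$(u)$ receives at most $3^{wD}$ different inputs. So one Compile process makes moves at no more than
$$3^{wD}B\,|E_t|\,2^{\lambda H}\tag{2}$$
sets.

### 2.4 The number of processes

**Lemma 7.** For each $t$, at most $B^2$ sets $M$ occur in calls Compile$(t,M)$.

*Proof.* Call a subset of $E_v$ *simple* if it is a union, possibly empty, of sets from this list:

- $E_v$;
- $\Delta(\ell)\cap E_v$, for literals $\ell$ of variables in $\partial v$;
- $E(C)\cap E_v$ and $Z(v,C)\cap E_v$, for clauses $C\in\partial v$.

Say that $L$ is *clean at $v$* if $E_v\setminus L$ is simple. This leaves at most $2^{2w+1}$ possibilities for $L\cap E_v$.

If the variable of $\ell$ has an occurrence outside $E_v$, then $\Delta(\ell)\cap E_v$ is simple. Indeed, either that variable is in $\partial v$, or it has no occurrence in $E_v$. In the latter case, every clause containing $\ell$ and meeting $E_v$ is in $\partial v$.

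It follows that *a completed Search or Detach at $u$ preserves cleanliness at every $v$ that is not a proper ancestor of $u$.* For $v$ incomparable with $u$, apply the preceding observation. For $v$ at or below $u$, a hit or a Detach removes all of $E_v$. A miss removes nothing or $Z(u,C)$. The latter is the union of $Z(v,C)$ and of sets $\Delta(\neg\ell)$ whose variables occur outside $E_v$. Moreover, either $C\in\partial v$ or $Z(v,C)=\emptyset$.

We now verify two invariants along the execution.

- (i) Every Search at $t$, and every Detach at $t$ called by Compile, starts clean at all nodes at or below $t$.
- (ii) Every Compile$(t,M)$ starts clean at all nodes at or below $\mathrm{Fr}(t,D)$.

The initial set $E$ is clean everywhere. By preservation, (ii) gives (i) for the calls made by Compile.

Consider a call satisfying (i). Its scan depths are nondecreasing. So before each subcall of scan $i$, the set is still clean at and below $\mathrm{Fr}(t,D_i)$, which gives (i) for that subcall. After all scans, it is clean at and below $\mathrm{Fr}(t,D)$. Deciding variables of $\partial t$ preserves this, since they occur outside $E_t$. This gives (ii) for the set handed over.

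By (i), a set handed over at $t$ is determined by a set clean at $t$, the clause of the enclosing Search if there is one, the scan outcomes, and the boundary decisions. There are at most $2^{2w+1}(w+1)P_{w+1}3^w<B^2$ choices. The root has just the initial call. ∎

**Proof of Theorem 1.** We have $\sum_t|E_t|\le(H+1)N$. By (1), (2) and Lemma 7, the trace has size at most
$$(H+1)\,N\,2^{\lambda H}B^33^{wD}\ \le\ N^{1+O(\lambda)}\,(\log N)\;2^{O\left(w^3(1+1/\lambda)^{w+1}\right)}.$$

For (a), take $\lambda$ to be a small constant times $\varepsilon$.

For (b), take $\lambda=10(w+1)/\ln\log N$. Then $(1+1/\lambda)^{w+1}\le(\log N)^{1/10}$. Also $w^3(\log N)^{1/10}=O(k\log N/\log\log N)$ when $k\le(\log N)^{1/3}$.

Lemma 4 completes the proof. ∎

## 3. The resolution lower bound

We first construct a formula $\Phi$ on a tree. Every refutation of $\Phi$ has a clause that mentions many variables or spans a large subtree. We then make many copies of each subtree and let selector variables choose the copy that counts. A random choice of selectors eliminates any given such clause with high probability.

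Fix integers $h,K\ge2$ with $30\log h\le K\le h$. Put
$$\beta=\lceil\log K\rceil,\qquad\lambda=\Big\lfloor\frac K{30\log h}\Big\rfloor,\qquad\Lambda=\lambda\beta,\qquad W=\frac{\Lambda(h+1)}2.$$
Since $\beta\le2\log h$,
$$5\Lambda+\lambda\log h+2\le K/2.\tag{3}$$

### 3.1 Networks with error-tolerant wires

Let $\Sigma=\{0,\dots,K\}$, and let $m$ be the power of two with $8K<m\le16K$. Identify $[m]$ with $\mathbb F_2^{\log m}$. Let the sets $A(z)$, $z\in\Sigma$, be the supports of distinct nonzero linear forms. Then
$$|A(z)\setminus A(z')|=m/4>2K\qquad(z\ne z').\tag{4}$$

A *type* is a relation $R(x;z_1,\dots,z_g)$ with $g\le7$ *ports* $z_i\in\Sigma$ and an optional Boolean *input* $x$. Each port is labelled left or right. Put $B_i(z)=A(z)$ for a left port and $B_i(z)=[m]\setminus A(z)$ for a right port.

The *encoding* $\widehat R$ is a Boolean function of $x$, if present, and of *port variables* $y_{i,a}$ for $i\le g$, $a\in[m]$. We call all these variables its *ends*. It is true iff some tuple $z$ satisfies
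$$R(x;z)\qquad\text{and}\qquad|\{a\in B_i(z_i):y_{i,a}=1\}|\le K\ \text{ for all }i.$$

A *network* is a set of typed nodes whose ports are paired by *wires*. Each wire joins a left port to a right port of another node. Given the inputs, a *solution* assigns values in $\Sigma$ to the wires so that every node's relation holds.

**Lemma 8.** For every type $R$ there is a network of $O(K^7)$ nodes, whose inputs correspond bijectively to the ends of $\widehat R$, with these properties.

1. It has a solution on input $\eta$ iff $\widehat R(\eta)$ holds.
2. Its nodes can be ordered so that $O(1)$ wires cross each cut of the order.
3. Each node has a *default tuple* satisfying its relation and depending only on its own input. For every $\eta$ satisfying $\widehat R$ and every single node $c$, some solution on $\eta$ gives $c$ its default tuple.

*Proof.* The following nondeterministic straight-line program tests $\widehat R$. Its registers $\xi,z_1,\dots,z_g,s$ range over $\Sigma$ and start with arbitrary values.

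- Require $\xi=x$. (Omit $\xi$ if there is no input.)
- For each tuple outside $R$: set $s=0$; for each coordinate, set $s=1$ if the corresponding register differs from the tuple; then require $s=1$.
- For each port $i$: set $s=0$; for each $a$, increment $s$ if $y_{i,a}=1$ and $a\in B_i(z_i)$. Fail if $s$ would exceed $K$.

There are $O(K^7)$ instructions. Each touches at most two registers and one end, and each end is read once.

Interleave two copies $P_0,P_1$ of this program, instruction by instruction, on separate registers. Add a shared register $e\in\{0,1\}$ that every instruction reads and preserves. An instruction of $P_j$ is enforced when $e=j$, and imposes no other condition when $e\ne j$.

Make each instruction a node, and join consecutive uses of each register by a wire. Initial and final register values are existentially quantified. For each end, add an input node wired to the two instructions that read it. Its relation says that each of its two wires carries either the input bit or the value 2. An enforced instruction rejects the value 2 on its input wire. Orient all wires arbitrarily.

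Each node has at most $4+2+1=7$ ports. Property 1 holds because exactly one copy is enforced. For property 2, use program order and place each input node next to its readers.

The default of an instruction in $P_j$ has $e=1-j$, the value 2 on its input wire, and zeros elsewhere. To realize it, run $P_{1-j}$ correctly and give all of $P_j$ its defaults. The default of an input node puts its bit on both wires. This is compatible with running either copy. ∎

### 3.2 The formula $\Phi$

Build a tree $T$ with all leaves at height 0. The root has height $h+1$. It has two children, joined by one wire, with no inputs and with relations $z=0$ and $z=1$. The children of every other internal node $u$ are the nodes of the network for its type $R_u$. Write $T_u$ for the subtree rooted at $u$.

Every non-root node has fresh port variables, which it *owns*. Its input, if any, is identified with the corresponding end of its parent. Thus each variable is an end of the nodes along one path, from its owner down to a leaf. We call that leaf *its leaf*.

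The formula $\Phi$ has two kinds of clauses.

- For each wire and each $a\in[m]$, a *wire clause* $y\vee y'$ on the $a$-th variables of its two ports. We call $y,y'$ *partners*. The common parent of their owners is the clause's *home*.
- For each leaf $u$, the canonical CNF of $\widehat R_u$, with one clause per falsifying assignment.

Let $V_u$ be the set of variables whose leaf is in $T_u$. Let $\Phi_u$ consist of the clauses whose home or leaf is in $T_u$. It is a formula on $V_u$.

For non-root $u$, the formula $\Phi_u$ implies $\widehat R_u$. To see this inductively, choose a witnessing tuple for each child. Suppose a wire receives $z$ on the left and $z'$ on the right. Every position in $A(z)\setminus A(z')$ has a 1 on some side, so there are at most $2K$ such positions. By (4), $z=z'$. The tuples therefore solve the network, and Lemma 8(1) applies.

At the root, the same argument gives $0=1$. So $\Phi$ is unsatisfiable.

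### 3.3 Every refutation has a costly clause

View a partial assignment $\sigma$ as a set of *facts*. The *site* of $y=0$ is the owner of $y$. The site of $y=1$ is the leaf of $y$. A node $u$ is *occupied* if $T_u$ contains a site. Define
$$c_u(\sigma)=\#\{\text{facts with site in }T_u\}+\beta\cdot\#\{v\in T_u:v\text{ is a proper ancestor of a site}\}.$$
The *cost* of $\sigma$ is $c_{\rm root}(\sigma)$. It is monotone and subadditive. The cost of a clause is the cost of its minimal falsifying assignment.

**Proposition 9.** Every resolution refutation of $\Phi$, with weakening allowed, has a clause of cost greater than $W$.

We use the standard Prover–Adversary game [1, 15]. The Prover holds $\sigma$, initially empty. In each step she either forgets facts or queries one variable.

Suppose the proposition fails. By walking backwards through the refutation and querying pivots, the Prover can always reach an assignment falsifying a clause of $\Phi$. Each assignment she holds is contained in the union of the falsifying assignments of two proof clauses. So its cost is at most $2W=\Lambda(h+1)$. We give an Adversary who defeats every such Prover.

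**The strategy.** The Adversary keeps an antichain of *committed* nodes, initially empty. Each committed $v$ has an assignment $\alpha_v$ to $V_v$ satisfying $\Phi_v$. A node is *free* if neither it nor any ancestor is committed.

Let $\varphi=\sigma\cup\bigcup_v\alpha_v$. A variable is *frozen* if $\varphi$ assigns it. Put $\theta(u)=\Lambda(\mathrm{ht}(u)+1)$. After every step the following will hold.

- **(I1)** $\varphi$ is consistent and falsifies no wire clause.
- **(I2)** Free nodes have $c_u\le\theta(u)$. Committed nodes have $c_v>\Lambda$.
- **(I3)** No two committed nodes are siblings.
- **(I4)** Let $v$ be committed, with default tuple $z$ for its input under $\alpha_v$. On each port $i$ of $v$, the assignment $\alpha_v$ has at most $K/2$ zeros outside $B_i(z_i)$.

When the Prover forgets, the Adversary releases every committed $v$ with $c_v\le\Lambda$ and discards $\alpha_v$. This preserves the invariants.

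When she queries a variable, he answers its frozen value, or 1 if it is not frozen. If some free nodes now violate $c_u\le\theta(u)$, they lie on one path. He *commits* the highest one, $u$, which replaces its committed descendants. He chooses $\alpha_u$ consistent with $\varphi$, giving the input of $u$ the value 1 unless it is frozen. Lemma 11 shows that a suitable $\alpha_u$ exists.

The cost bound gives $\mathrm{ht}(u)<h$, so $u$ has default tuples. The strategy also has this property:

> (∗) A variable becomes frozen to 0 only when a node $u$ at or above its owner is committed. At that time $c_u>\theta(u)$.

**Lemma 10.** Suppose the invariants have held through the end of the current step. Then every free non-root node $t$ has at most $K/2-1$ frozen ends.

*Proof.* Times refer to ends of steps. Let $\tau_0$ begin the current maximal interval during which $t$ is free. At $\tau_0$, either the game started or a node at or above $t$ was released. So at that time $c_t\le\Lambda$, and $T_t$ had no committed node. By (∗), at most $\Lambda$ port variables of $t$ are now frozen to 0.

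If $t$ is a leaf, at most $\theta(t)=\Lambda$ ends are frozen to 1, and (3) finishes the proof.

Otherwise, each end frozen to 1 is the input of a distinct occupied child. Indeed, it is either assigned by $\sigma$ or belongs to $V_v$ for a committed descendant $v$, and committed nodes are occupied. By (3), it suffices to show that $t$ has at most $4\Lambda+\lambda\log h$ occupied children.

At most $\Lambda$ children have been occupied continuously since $\tau_0$. List the other occupied children as $u_1,\dots,u_r$, ordered by the times $\tau_i>\tau_0$ at which their current occupation began. Let $a_i\ge1$ be the minimum of $c_{u_i}$ from $\tau_i$ until now, and put $s_i=a_1+\dots+a_i$. We claim
$$s_{i-1}\le2\Lambda+\lambda a_i.\tag{5}$$

At a time attaining $a_i$, take a fact with site $v$ at distance $\delta$ below $u_i$. Then $\beta\delta\le a_i$.

If $v$ is a leaf, then $s_{i-1}\le\theta(t)=\Lambda(\delta+2)$, which proves (5).

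Otherwise the fact is a zero owned by $v$. Its variable was not frozen just before $\tau_i$, when $t$ was free and $u_i$ was unoccupied. By (∗), at some time at or after $\tau_i$ we had $c_{u_i}>\theta(v)$. At that time $u_1,\dots,u_{i-1}$ contributed at least $s_{i-1}$ to $c_t\le\theta(t)$. Hence $s_{i-1}\le\theta(t)-\theta(v)=\Lambda(\delta+1)$, which again proves (5).

Rewrite (5) as
$$s_i-2\Lambda\ge(1+1/\lambda)(s_{i-1}-2\Lambda).$$
If $r\ge3\Lambda$, then $s_{3\Lambda}-2\Lambda\ge\Lambda$, while $s_r\le\Lambda(h+1)$. So $(1+1/\lambda)^{r-3\Lambda}\le h$. Since $(1+1/\lambda)^\lambda\ge2$, we get $r\le3\Lambda+\lambda\log h$. ∎

**Lemma 11.** Each commitment can be made so that (I1)–(I4) hold.

*Proof.* Consider the moment after the answer and before the commitment. Invariants (I1), (I3) and (I4) still hold. The answer freezes at most one variable, so every free non-root node has at most $K/2$ frozen ends.

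For a free node $c$ and a tuple $z$, *fill* its ports as follows. Frozen variables keep their values. An unfrozen $y_{i,a}$ gets 0 if $a\in B_i(z_i)$ and its partner is not frozen to 0. Otherwise it gets 1. If $R_c(x;z)$ holds, the filling satisfies $\widehat R_c$ provided that:

> (†) On each port $i$, at most $K/2$ positions in $B_i(z_i)$ have a partner frozen to 0.

*Claim.* Let $t$ be free and not the root. Every assignment $\eta$ to its ends that satisfies $\widehat R_t$ and is consistent with $\varphi$ extends to a satisfying assignment of $\Phi_t$ consistent with $\varphi$.

We use induction on height; leaves are immediate. By (I3), $t$ has at most one committed child. By Lemma 8, choose a network solution on $\eta$ in which that child, if any, has its default tuple. Keep that child's assignment. Fill the ports of the other children according to the solution.

Condition (†) holds for a free neighbour because it has at most $K/2$ frozen ends. It holds for a committed neighbour by (I4), since the sets $B_i(z_i)$ on the two sides of a wire are complementary. Induction therefore extends all the fillings.

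It remains to check the wire clauses with home $t$. Two frozen partners are not both zero, by (I1). An unfrozen partner of a frozen zero gets 1. Of two unfrozen partners, one lies outside its set $B_i(z_i)$ and gets 1. This proves the claim.

Now let $u$ be the node to be committed. Its parent $t$ satisfies $c_t\le\theta(t)$, so the siblings of $u$ have total cost less than $\theta(t)-\theta(u)=\Lambda$. By (I2) at the previous step, they are all free.

Give the input of $u$ its frozen value, or 1 if it is unfrozen. Fill the ports of $u$ using its default tuple. Condition (†) holds, so the claim supplies $\alpha_u$.

No new zero on a port of $u$ has a partner frozen to zero, which gives (I1). Choosing the highest violating node gives (I2). The siblings are free, which gives (I3). Zeros outside the sets $B_i(z_i)$ were already frozen, which gives (I4). ∎

**Proof of Proposition 9.** The assignment $\sigma$ never falsifies a wire clause or a clause of a committed subtree. A free leaf has at most $K/2$ frozen ends. Setting its unfrozen port variables to 0 satisfies its encoding, as witnessed by a default tuple. So $\sigma$ never falsifies a clause of $\Phi$, a contradiction. ∎

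### 3.4 From cost to size

Using selectors and a random restriction follows the idea of relativization; see Dantchev and Riis [8]. Here we must also keep the incidence treewidth small.

Form a tree $T^*$ by recursively replacing each child subtree of $T$ with $4^\beta$ copies. For each copy $t^*$ of $t$ and each child $u$ of $t$, introduce $2\beta$ *selector* bits naming one copy of $u$ under $t^*$.

For each wire clause $C=y\vee y'$ and each copy $t^*$ of its home, introduce a selector bit naming one of two *versions* $\gamma=(C,t^*,j)$, $j\in\{0,1\}$. Each version has a variable $y_{\gamma,v}$ for every copy $v$ of the leaf of $y$ below $t^*$. It has analogous variables for $y'$.

The formula $\Psi$ consists of the following constraints. Items 1, 2 and 5 are written in canonical CNF.

1. Variables $\mathrm{act}(u^*)$ mark *active* nodes. The root is active. Any other node is active iff its parent is active and selects it.
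2. A variable $\mathrm{act}(\gamma)$ is true iff $t^*$ is active and version $\gamma$ is selected.
3. Each version has the *long clause*
$$\neg\mathrm{act}(\gamma)\vee\bigvee_vy_{\gamma,v}\vee\bigvee_{v'}y'_{\gamma,v'}.$$
4. Each variable $y_{\gamma,v}$ has the clause $\neg\mathrm{act}(\gamma)\vee\neg y_{\gamma,v}\vee\mathrm{act}(v)$.
5. If a copy $v$ of a leaf $u$ is active, then $\widehat R_u$ holds with each end $y$ replaced by $\bigvee_\gamma(\mathrm{act}(\gamma)\wedge y_{\gamma,v})$. This disjunction ranges over the two relevant versions.

A satisfying assignment of $\Psi$ would give one of $\Phi$ on the active copies and versions. So $\Psi$ is unsatisfiable.

**Lemma 12.** $\Psi$ has length $2^{O(h\log K)}$ and incidence treewidth $O(K)$.

*Proof.* The tree $T^*$ has $K^{O(h)}$ nodes. Charge each occurrence of $y_{\gamma,v}$ to the leaf $v$. Then each node contributes length $2^{O(K)}$. Since $K\le h$, the length bound follows.

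For a copy $u^*$ of $u$, define a set $I(u^*)$ of incidence vertices. It contains $\mathrm{act}(u^*)$. For each end of $u$, it also contains the long clauses and activity variables of the two versions of that end's wire clause whose home is above $u^*$. Thus $|I(u^*)|=O(K)$.

We recursively build a decomposition for each subtree, with top bag containing $I(u^*)$. At a leaf $v$, use $I(v)$ together with all variables $y_{\gamma,v}$.

At an internal $t^*$, use a path with one bag for each child $u$ of $t$, in the order of Lemma 8(2). (At the root, use either order.) The bag for $u$ contains:

- $I(t^*)$ and the selector bits for $u$;
- the long clauses, version selectors and version activity variables of the $O(1)$ wires touching or passing over $u$.

For each copy $u^*$ under $t^*$, attach a duplicate of this bag with $\mathrm{act}(u^*)$ added. It contains $I(u^*)$, so attach the decomposition for $u^*$ below it.

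Every other clause has all its variables in one bag and can be given its own pendant bag. The bags containing any given vertex are connected, and all bags have size $O(K)$. ∎

**Proposition 13.** Every resolution refutation of $\Psi$ has size $2^{\Omega(W)}$.

*Proof.* Define a random restriction $\rho$. Choose all selectors uniformly, and set the activity variables accordingly. For inactive $\gamma$, set each $y_{\gamma,v}$ to an independent uniform bit. For active $\gamma$ and inactive $v$, set $y_{\gamma,v}=0$. Exactly one copy of each variable of $\Phi$ remains, and $\Psi|_\rho$ is $\Phi$ up to renaming.

Fix a non-tautological clause with minimal falsifying assignment $\tau$. We bound the probability that it *survives*, meaning that $\rho$ does not satisfy it, and that its restriction has cost greater than $W$. Let $r$ count the pairs $(C,t^*)$ for which $\tau$ assigns some variable $y_{\gamma,v}$ of one of their versions.

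For each such pair, fix one such variable. With probability $1/4$, the other version is selected and the variable's random bit contradicts $\tau$. These events are independent. So the survival probability is at most $(3/4)^r$, which is $2^{-\Omega(W)}$ if $r\ge W/14$.

If $r=0$, the restricted cost is zero. Suppose $0<r<W/14$. For each of the $r$ pairs, mark $t^*$. For each of its two versions and two partners, also mark one leaf $v$ with $\tau(y_{\gamma,v})=1$, if one exists. Let $Y$ consist of the marked nodes and their ancestors. This tree has at most $5r$ leaves and does not depend on $\rho$.

If the clause survives, its restriction has at most $2r$ facts. Each remaining zero has an active marked home. Each remaining one has an active marked leaf, because $\rho$ sets all other copies of that variable in the same version to zero. So the restricted cost is at most $2r+\beta(X+1)$, where $X$ counts the active non-root nodes of $Y$.

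We claim that $\mathbb E[2^{\beta X}]\le2^{5r}$. Let $n(v)$ count the leaves of $Y$ at or below $v$. Let $G(v)$ be the analogous expectation for the proper descendants of $v$, conditioned on $v$ being active. We show $G(v)\le2^{n(v)}$ by induction; leaves have $G(v)=1$.

Consider one selector at $v$, and let $u_1,\dots,u_p$, $p\ge1$, be its choices that lie in $Y$. It contributes a factor of at most
$$1+\sum_i4^{-\beta}2^\beta G(u_i)\ \le\ 1+\tfrac12\sum_i2^{n(u_i)}\ \le\ 2^{\sum_in(u_i)}.$$
The factors of different selectors multiply, by independence. This proves the claim.

By Markov's inequality, the probability in question is at most $2^{7r+\beta-W}$. This is at most $2^{-W/4}$, because $W\ge4\beta$.

Every restriction of a refutation of $\Psi$ is a refutation of $\Phi$ with weakening. By Proposition 9, it always has a clause of cost greater than $W$. A union bound over the clauses completes the proof. ∎

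**Proof of Theorem 2(a).** Take $K=\lfloor k/C_1\rfloor$ and $h=\lfloor\log N/(C_2\log K)\rfloor$, for large constants $C_1,C_2$. For sufficiently large $C_0$ and $N$, we have $30\log h\le K\le h$. By Lemma 12, $\Psi$ has length at most $N$ and incidence treewidth at most $k$. Finally,
$$W=\Omega\Big(\frac{Kh\log K}{\log h}\Big)=\Omega\Big(\frac{k\log N}{\log\log N}\Big),$$
and Proposition 13 applies. ∎

## 4. The Decision-DNNF lower bound

Theorem 2(b) follows from part (a) and the next reduction, after adjusting $c_0$ and $C_0$.

**Lemma 14.** Let $F$ be an unsatisfiable CNF of length $N$ and incidence treewidth at most $k$, with no empty clause. There is a monotone CNF $F^+$ of length $O(N)$ and incidence treewidth $O(k)$ such that a Decision-DNNF of size $s$ for $F^+$ yields a resolution refutation of $F$ of size $O(Ns)$.

*Proof.* Replace each occurrence $(\ell,C)$ by a new variable $o_{\ell,C}$, and add the clause $\neg o_{\ell,C}\vee\ell$. Call the result $G$. It is unsatisfiable, and substituting $\ell$ for $o_{\ell,C}$ turns a refutation of $G$ into one of $F$.

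Let $G^\circ$ be $G$ together with $x\vee\neg x$ for each of its variables. Distinct clauses of $G^\circ$ share at most one literal. Obtain $F^+$ from $G^\circ$ by replacing each literal $\ell$ with a positive variable $p_\ell$.

The incidence graph of $G$ is a subdivision of that of $F$. In each bag of a decomposition for $G$, replace $x$ by $p_x$, $p_{\neg x}$ and their common clause. This proves the treewidth bound. The length bound is immediate.

Take a Decision-DNNF for $F^+$. Replace unsatisfiable nodes by the 0-sink and delete unreachable nodes. Every nonzero function $f$ computed at a node is now a restriction of $F^+$: follow a path to the node, and satisfy the other side of each conjunction on the path.

Thus $f$ is monotone. Call its minimal implied clauses *primes*, and identify them with sets of literals of $G$. Each prime $c$ is contained in a clause $C$ of $G^\circ$ such that no literal of $C\setminus c$ occurs in any prime of $f$. If $|c|\ge2$, only one clause of $G^\circ$ contains $c$; call it the *parent* of $c$.

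Call $x$ *open* in $f$ if $\{x,\neg x\}$ is a prime. Let $\tau(f)$ consist of these literals:

- (a) $\ell$, for each unit prime $\{\ell\}$;
- (b) $\neg\ell$, for $\ell\in C\setminus c$, where $c$ is a non-unit prime with parent $C$;
- (c) $\neg\ell$, for each $\ell$ that lies in a non-unit prime and whose variable is not open.

The set $\tau(f)$ assigns no open variable. It assigns every other variable appearing in a prime.

Call a nonzero $f$ *bad* if $\tau(f)$ is consistent but no extension of it satisfies $f$ under the reading $p_\ell=\ell$. For each node computing a bad $f$, we derive from $G$ a clause falsified by $\tau(f)$, using $O(N)$ new steps. Sinks are never bad.

*Conjunction.* If $f=f_1\wedge f_2$, the primes of $f$ are those of $f_1$ together with those of $f_2$. Hence $\tau(f)=\tau(f_1)\cup\tau(f_2)$. Under this assignment, the two factors depend on disjoint sets of open variables. So one factor is bad, and we reuse its clause.

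*Decision on $p_\ell$.* If $f$ does not depend on $p_\ell$, reuse a child's clause. Otherwise consider each $q\in\{\ell,\neg\ell\}$ consistent with $\tau(f)$, and put $\sigma=\tau(f)\cup\{q\}$. It suffices to derive a clause falsified by each such $\sigma$, and then resolve at most once.

Let $f'$ be the child with $p_\ell=1$ if $q=\ell$, and with $p_\ell=0$ otherwise. By (a), $f'$ is nonzero. Each prime of $f'$ is a prime of $f$, possibly with $\ell$ deleted when $q=\neg\ell$.

Let $\sigma'$ be $\sigma$ together with the unit primes of $f'$. Each added literal $u$ comes from a prime $\{u,\ell\}$ with $u\ne\neg\ell$. Its parent is a clause of $G$ whose other literals are all false under $\sigma$. So $u$ follows from $\sigma$ by unit propagation. If $\sigma'$ is inconsistent, these clauses give the required derivation.

Suppose $\sigma'$ is consistent. We claim that $\tau(f')\subseteq\sigma'$. This is immediate for literals of kinds (a) and (b). For kind (c), let $r$ lie in a non-unit prime of $f'$, with its variable not open in $f'$. There are three cases.

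- Its variable was not open in $f$. Then $\neg r\in\tau(f)$.
- Its variable was open and is the decided one. Then $r=\neg\ell$. Also $q=\ell$, since otherwise $\{r\}$ would be a prime of $f'$. So $\neg r\in\sigma$.
- Its variable was open and is not the decided one. Then $\{r,\neg r\}$ is implied by $f'$ but is not prime. So $\{\neg r\}$ is a unit prime of $f'$.

This proves the claim.

Every variable open in $f'$ was open in $f$, is not the decided variable, and appears in no unit prime of $f'$. So $\sigma'$ does not assign it. If some extension of $\tau(f')$ satisfied $f'$, its values on the open variables could therefore be combined with $\sigma'$. The result would extend $\tau(f)$ and satisfy $f$, a contradiction.

Hence $f'$ is bad, and its derived clause is falsified by $\sigma'$. Resolving away the propagated literals takes $O(N)$ steps and gives a clause falsified by $\sigma$.

Finally, $\tau(F^+)$ consists exactly of the unit clauses of $G$, which are consistent because they are all positive. Since $G$ is unsatisfiable, the root is bad. Resolving its clause with these units completes the refutation. ∎
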